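\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\CC}{\mathbb{C}}
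\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\coh}{{\rm H}}
\newcommand{\ZG}{{\rm Z}G}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ot}{\otimes}
\newcommand{\Wedge}{{\textstyle\bigwedge}}

\title[Singular Calogero--Moser spaces]
{Singular Calogero--Moser spaces: equivariant cohomology and eigenspace filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complex reflection group $G$ acting on a vector space $\h$ determines a skew group algebra $S(\h\oplus\h^*)\# G$ with a family of deformations whose centers are large. The spectra of these centers are the Calogero--Moser spaces. For most groups all of these spaces are singular, and the underlying orbifold has no symplectic resolution. We determine, modulo torsion, the equivariant cohomology ring of the locus fixed by an arbitrary root of unity $\zeta$ in an arbitrary Calogero--Moser space. It is the Rees algebra of the span of the family idempotents of $G$, for a filtration built from the codimensions of eigenspaces of group elements. The case $\zeta=1$ gives the ring isomorphism conjectured by Bonnaf\'e and Rouquier, modulo torsion, for all groups and all parameters. We deduce a description of equivariant K-theory, a character-theoretic description of the connected components of the fixed loci, and a multiplicative McKay correspondence for singular minimal models. The proofs do not use the classification of reflection groups.
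\end{abstract}

\maketitle

\section{Introduction}

Let a finite group $G$ act faithfully on a complex symplectic vector space $V$. The codimensions of the fixed spaces $V^g$ filter the center $\ZG$ of the group algebra, and the graded algebra $\gr\ZG$ arises in both algebra and geometry. Shepler and Witherspoon~\cite{SW} locate it inside the Hochschild cohomology of $S(V)\#G$, as the invariant part of their volume algebra. Ginzburg and Kaledin~\cite{GK} show that it is the cohomology ring of any symplectic resolution of $V/G$, extending work of Lehn and Sorger~\cite{LS} and Vasserot~\cite{Va} on Hilbert schemes. Deformation theory connects the two results. The algebra $S(V)\#G$ deforms to symplectic reflection algebras $H_c$, and the spectrum $X_c$ of the center of $H_c$ is a deformation of $V/G$, the \emph{Calogero--Moser space}. Etingof and Ginzburg~\cite[Theorem~1.8]{EG} prove that $\coh^\bullet(X_c)\cong\gr\ZG$ when $X_c$ is smooth.

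Smoothness is rare. Suppose that $V=\h\oplus\h^*$, where $G$ acts on $\h$ as a complex reflection group. If $G$ is irreducible, then a smooth $X_c$ or a symplectic resolution exists only for the symmetric groups, the groups $G(\ell,1,n)$, and $G_4$ (see~\cite{Be1}). The theorems above therefore say nothing about the geometry attached to Weyl groups of types $D$, $E$, $F$, or to 33 of the 34 exceptional complex reflection groups.

Bonnaf\'e and Rouquier proposed a replacement. The torus $T=\CC^\times$ acts on $X_c$ with finitely many fixed points. These partition the irreducible characters of $G$ into \emph{families}, and the idempotents of the families span a subalgebra $A_c$ of $\ZG$. Conjectures COH and ECOH of~\cite{BR} assert that
$$
\coh^\bullet(X_c)\cong\gr A_c
\qquad\text{and}\qquad
\coh^\bullet_T(X_c)\cong\Rees(A_c),
$$
where $A_c$ carries the codimension filtration. Bonnaf\'e and Shan~\cite{BS} proved the second statement for smooth $X_c$. The loci $X_c^\zeta$ fixed by roots of unity $\zeta\in T$ are of equal interest, as they are expected to reflect the $d$-Harish-Chandra theory of finite reductive groups~\cite{Bo}. For smooth $X_c$, Bonnaf\'e and Maksimau~\cite{BM} described these loci case by case.

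In this paper, we treat all reflection groups, all parameters, and all roots of unity at once. Let $F_i^\zeta$ be the span of the class sums of those $g$ for which $1-\zeta g$ has rank at most $i$ on $\h$. Our main result (Theorem~\ref{main}) is an isomorphism of graded $\CC[\hbar]$-algebras
$$
\coh^\bullet_T(X_c^\zeta)/\text{torsion}\ \ \cong\ \
\bigoplus_{j\geq0}\hbar^j\,\bigl\{z\in A_c: zF_i^\zeta\subset F^\zeta_{i+j}\text{ for all }i\bigr\}.
$$
For $\zeta=1$, the right side is $\Rees(A_c)$. We identify the torsion as the part of cohomology whose Hodge-theoretic weight is less than its degree, but we do not compute it.

We borrow two ideas. The first, from Bonnaf\'e and Shan~\cite{BS} (compare~\cite{Va}), is to produce cohomology classes from Chern characters of the module $H_ce$, where $e$ is the averaging idempotent. When $X_c$ is singular this module is not a vector bundle, so its Chern characters live on a blowup. The second is Deligne's use of weights to compare the cohomology of a proper variety with that of a proper cover~\cite{De}. Our spaces are affine, and the main geometric step is to show that they obey the same weight bounds as proper varieties. In the smooth case one may finish by counting dimensions with the theorem of Etingof and Ginzburg. No such count is available here, and we degenerate to $S(V)\#G$ and use its Koszul complex instead.

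In Section~\ref{sec:filtrations}, we define the filtrations and relate them to the volume algebra. Section~\ref{sec:CM} recalls the facts we need about Calogero--Moser spaces. In Section~\ref{sec:koszul}, we turn modules into vector bundles and study two Koszul complexes. Section~\ref{sec:weights} contains the weight bound (Theorem~\ref{weights}), and Section~\ref{sec:main} contains the proof of the main theorem.

In Section~\ref{sec:fixed}, we read the connected components of $X_c^\zeta$ from the families and the character table (Corollary~\ref{components}), and we compute equivariant K-theory modulo torsion (Corollary~\ref{Ktheory}). In Section~\ref{sec:minimal}, we give a form of the theorem of Ginzburg and Kaledin for the minimal models of $V/G$, which exist for every $G$ (Theorem~\ref{minimal}).

Finally, in Section~\ref{sec:ordinary}, we turn to ordinary cohomology. We show that the two conjectured isomorphisms hold as stated precisely when $X_c$ has no odd cohomology. An example shows that the quotient by torsion cannot be omitted from the main theorem.

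\section{Eigenspace filtrations and the volume algebra}\label{sec:filtrations}

We first describe the algebraic side of the main theorem. Let $\h$ be a complex vector space of dimension $n$, and let $G\subset\GL(\h)$ be a finite group generated by reflections. Set $V=\h\oplus\h^*$. We identify each $\chi$ in $\Irr G$ with a module affording it and write $e_\chi$ for its central idempotent. Throughout, $\zeta$ denotes a root of unity, and
$$\cod_\zeta(g):=\rank\,(1-\zeta g\mid\h)$$
is the codimension of the $\zeta^{-1}$-eigenspace of $g$.

\begin{defn}
Let $F_i^\zeta\subset\ZG$ be the span of the class sums of the elements $g$ with $\cod_\zeta(g)\leq i$. For a unital subalgebra $A$ of $\ZG$ and $j\geq0$, set
$$
A_j^\zeta=\{z\in A: zF_i^\zeta\subset F_{i+j}^\zeta\text{ for all }i\},
\qquad
\Rees^\zeta(A)=\bigoplus_{j\geq0}\hbar^jA_j^\zeta\ \subset A[\hbar].
$$
\end{defn}

We give $\hbar$ degree $2$. Since $A_j^\zeta A_k^\zeta\subset A^\zeta_{j+k}$, the space $\Rees^\zeta(A)$ is a graded $\CC[\hbar]$-algebra.

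\begin{lemma}\label{zetaone}
For all $j\geq0$, we have $A^1_j=A\cap F^1_j$.
\end{lemma}
\begin{proof}
As $1\in F_0^1$, we have $A_j^1\subset F_j^1$. The identity $1-gh=(1-g)+g(1-h)$ gives $F^1_jF^1_i\subset F^1_{i+j}$, and hence the other inclusion.
\end{proof}

We write $\Rees(A)=\Rees^1(A)$ and $\gr A=\Rees(A)/\hbar\Rees(A)$.

\begin{remark}\label{volume}
The fixed space $V^g$ has codimension $2\cod_1(g)$. By~\cite[Section~8]{SW}, $\gr\ZG$ is the $G$-invariant part of the volume algebra, a subalgebra of ${\rm HH}^\bullet(S(V)\#G)$ under cup product. By Lemma~\ref{zetaone}, each $\gr A$ is a subalgebra of it.
\end{remark}

The filtration $F^\zeta$ will arise from orders of poles. Define a $\CC[[\hbar]]$-lattice
$$
\Lambda^\zeta=\Bigl\{\sum_ga_g\,g\in\CC((\hbar))\ot\ZG\ :\ \hbar^{\,n-\cod_\zeta(g)}a_g\in\CC[[\hbar]]\text{ for all }g\Bigr\}.
$$

\begin{lemma}\label{lattice}
Let $z\in\ZG$, $g\in G$, and $j\geq0$.

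(i) We have $\hbar^jz\Lambda^\zeta\subset\Lambda^\zeta$ if and only if $z\in(\ZG)^\zeta_j$.

(ii) For either sign, the power series
$$\det(1-\zeta^{-1}e^{\pm\hbar}g\mid\h^*)=\det(1-\zeta^{-1}e^{\pm\hbar}g^{-1}\mid\h)$$
vanishes to order exactly $n-\cod_\zeta(g)$.
\end{lemma}
\begin{proof}
The elements $\hbar^{\cod_\zeta(C)-n}C$, for class sums $C$, form a basis of $\Lambda^\zeta$. The product of such an element with $\hbar^jz$ lies in $\Lambda^\zeta$ exactly when $zC\in F^\zeta_{\cod_\zeta(C)+j}$. This gives (i). The order in (ii) is the multiplicity of $\zeta^{-1}$ as an eigenvalue of $g$ on $\h$.
\end{proof}

\section{Calogero--Moser spaces and families}\label{sec:CM}

In this section, we fix notation and state the known results on which we rely. Let $c$ be a conjugation-invariant complex function on the set of reflections in $G$. The algebra $H=H_c$ is the quotient of the skew group algebra of the tensor algebra of $V$ by the relations
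$$
[x,x']=[y,y']=0,\qquad [y,x]=\sum_sc(s)\,\langle y,\,{}^sx-x\rangle\,s
$$
for $x,x'\in\h^*$ and $y,y'\in\h$. Let $Z$ be its center, let $X=X_c=\Spec Z$, and let $e=|G|^{-1}\sum_gg$.

We grade $H$ by placing $\h^*$, $G$, and $\h$ in degrees $1$, $0$, and $-1$. An element $t$ of $T=\CC^\times$ acts in degree $k$ by $t^k$, so graded $Z$-modules are $T$-equivariant sheaves on $X$. Cohomology has complex coefficients unless otherwise indicated. We write $\coh_T^\bullet({\rm pt})=\CC[\hbar]$, where $\hbar$ is the first Chern class of a line placed in degree $1$. We also filter $H$, with $G$ in filtration $0$ and $V$ in filtration $1$.

\begin{itemize}
\item[(C1)] (Etingof and Ginzburg~\cite{EG}.) Multiplication $S(\h^*)\ot S(\h)\ot\CC G\to H$ is bijective. The center $Z$ contains the polynomial ring $R=S(\h^*)^G\ot S(\h)^G$, over which $H$ is finite. Multiplication by $e$ is an isomorphism $Z\to eHe$. The associated graded algebras of $H$ and $Z$ are $S(V)\#G$ and $S(V)^G$.

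\item[(C2)] (Brown and Gordon~\cite[Sections~3 and~7]{BG}.) The algebra $Z$ has a $T$-invariant Poisson bracket, which lowers the filtration by $2$ and induces the symplectic bracket on $S(V)^G$. Each derivation $\{f,-\}$ of $Z$ extends to a derivation $D_f$ of $H$. The variety $X$ has finitely many symplectic leaves, and these are smooth locally closed subvarieties. Each leaf of $V/G$ is the image of the set of vectors with a given stabilizer.

\item[(C3)] (Gordon~\cite{Go}; see also~\cite{BR}.) For $\chi\in\Irr G$, the module $H\ot_{S(\h)\#G}\chi$, where $\h$ acts on $\chi$ by zero, has a unique graded simple quotient $L(\chi)$. The center acts on $L(\chi)$ through a point $p_\chi$ of $X^T$, and every point of $X^T$ arises in this way.
\end{itemize}

The fibers of $\chi\mapsto p_\chi$ are the \textbf{families}. For $p\in X^T$ set $e_p=\sum_{p_\chi=p}e_\chi$, and let $A_c$ be the span of the $e_p$. We write $z=\sum_pz(p)e_p$ for $z$ in $A_c$. Thus $A_c$ is the algebra of functions on $X^T$, and
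$$\coh_T^\bullet(X^T)=A_c[\hbar].$$

We shall also use the degeneration of $H$ to $S(V)\#G$. Let $\bH$ be the subalgebra of $H[u]$ generated by $u$, $G$, and $uV$. Let $\bZ$ be its center, and set $\cX=\Spec\bZ$. These algebras are the Rees algebras of the filtered algebras $H$ and $Z$. By (C1),
$$
\bH/u\bH=S(V)\#G,\qquad \bH[u^{-1}]=H[u^{\pm1}].
$$
So the map $u:\cX\to\CC$ has fiber $V/G$ over $0$, and the complement of this fiber is $X\times\CC^\times$. The torus $T$ acts on $\cX$ and fixes $u$. The grading by powers of $u$ gives a second, commuting action of $\CC^\times$, which contracts $\cX$ to a point, its \textbf{vertex}. The $\CC[u]$-bilinear bracket $u^{-2}\{-,-\}$ makes $\bZ$ a Poisson algebra.

Let $\Aff=\Spec R$, a representation of $T$ of dimension $2n$ with no zero weight. Sending $f\in R$ of polynomial degree $k$ to $u^kf$ defines a finite $T$-equivariant map $\cX\to\Aff\times\CC$.

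\section{Flattenings and Koszul complexes}\label{sec:koszul}

We now pass from modules to vector bundles and record what the representation theory of $H$ says about their Chern characters.

\begin{defn}\label{flattening}
Let $M$ be a finitely generated graded $H$-module whose annihilator in $Z$ is prime. It is a coherent sheaf of some rank $r>0$ on an irreducible $T$-stable subvariety $Y$ of $X$. The \textbf{flattening} $\pi:Q\to X$ of $M$ is the closure, in the Grassmannian of locally free quotients of $M$ of rank $r$, of the open subset of $Y$ where $M$ is locally free. We write $\cP$ for the universal quotient bundle on $Q$.
\end{defn}

The map $Q\to Y$ is projective, birational, and $T$-equivariant. As $Q$ is integral, $\cP$ is the quotient of $\pi^*M$ by its torsion subsheaf. Hence $H$ acts on $\cP$ by $\cO_Q$-linear maps, with $Z$ acting through $\pi$. For $p\in X^T$, we write $Q^T_p$ for the fixed locus of $T$ in $\pi^{-1}(p)$.

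Every flattening extends over $\cX$. Indeed, let $\mathbf M\subset M[u^{\pm1}]$ be the $\bH$-submodule generated by a finite set of homogeneous generators of $M$. Its annihilator in $\bZ$ is prime, and $\mathbf M[u^{-1}]=M[u^{\pm1}]$. The same construction, applied to $\mathbf M$, gives a $T$-variety $\cQ$, projective over $\cX$, with an equivariant bundle of $\bH$-modules. We again call this bundle $\cP$. Over $u\neq0$ we recover $Q\times\CC^\times$ and the pullback of the original bundle. On the fiber $\cQ_0$ over $u=0$, we obtain a bundle of $S(V)\#G$-modules.

\begin{lemma}\label{koszul}
Let $Q$, $\cQ$, and $\cP$ be as above.

(i) Let $\Wedge^\bullet\h^*\ot\cP$ be the Koszul complex for the action of $S(\h^*)$. If $p\in X^T$ and $p\neq p_\chi$, then $\Hom_G(\chi,\Wedge^\bullet\h^*\ot\cP)$ is exact at every point of $\pi^{-1}(p)$.

(ii) The Koszul complex $\Wedge^\bullet V\ot\cP$ on $\cQ_0$ is exact at every point whose image in $\Aff$ is nonzero.
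\end{lemma}
\begin{proof}
(i) Consider the right $H$-module $N=\chi^*\ot_{S(\h^*)\#G}H$, where $\h^*$ acts on $\chi^*$ by zero. Since $H$ is free over $S(\h^*)\#G$, the homology of our complex at a point $y$ is $\Tor^H_\bullet(N,\cP_y)$.

The module $N\cong\chi^*\ot S(\h)$ is generated by its degree zero part $\chi^*$. By Schur's lemma, any $f\in Z$ of degree zero acts on that part, and so on all of $N$, by a scalar. This scalar is $f(p_\chi)$, because
$$N\ot_HL(\chi)=\chi^*\ot_{\CC G}\bigl(L(\chi)/\h^*L(\chi)\bigr)\neq0.$$
Homogeneous functions of nonzero degree vanish on $X^T$, so we may choose $f$ of degree zero with $f(p_\chi)=0$ and $f(p)=1$. For $y$ in $\pi^{-1}(p)$, this central element acts on $\Tor^H_\bullet(N,\cP_y)$ both as $0$ and as $1$. The homology therefore vanishes.

(ii) At such a point $y$, some element of $R\subset S(V)$ without constant term acts on $\cP_y$ by a nonzero scalar. Hence $\Tor_\bullet^{S(V)}(\CC,\cP_y)=0$.
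\end{proof}

Let $\eta$ be either $\zeta$ or $\zeta^{-1}$, and set
$$q=\eta\,e^\hbar.$$
Let $S$ be a $T$-space on which $\zeta$ acts trivially, and set $\widehat\coh_T(S)=\prod_k\coh_T^{2k}(S)$. An equivariant bundle $\cE$ on $S$ splits into eigenbundles $\cE_\alpha$ for $\eta$. Its \textbf{twisted Chern character} is
$$\ch(\cE)=\sum_\alpha\alpha\,\ch^T(\cE_\alpha)\ \in\ \widehat\coh_T(S),$$
where $\ch^T$ is the usual equivariant Chern character. It is additive on exact sequences and multiplicative, and it takes the value $q$ on a trivial line bundle in degree $1$. If $G$ also acts on the fibers of $\cE$, commuting with $T$, set
$$\ch_g(\cE)=\sum_{\chi\in\Irr G}\chi(g)\,\ch\Hom_G(\chi,\cE).$$
Tensoring $\cE$ with a graded $G$-module multiplies $\ch_g(\cE)$ by the graded trace of $g$ on that module. For a flattening $Q$, we define
\begin{equation}\label{theta}
\Theta=\sum_{g\in G}\det(1-qg\mid\h^*)\,\ch_g(\cP)\;g^{-1}\ \in\ \widehat\coh_T(Q^\zeta)\ot\ZG.
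\end{equation}

\begin{prop}\label{block}
Let $z\in A_c$ and $p\in X^T$. Then $z\Theta=z(p)\Theta$ after restriction to $Q_p^T$.
\end{prop}
\begin{proof}
Set $\kappa_\chi=\sum_i(-1)^i\ch\Hom_G(\chi,\Wedge^i\h^*\ot\cP)$. The coefficient of $g^{-1}$ in $\Theta$ is $\sum_\chi\chi(g)\kappa_\chi$, so
$$\Theta=\sum_\chi\frac{|G|}{\chi(1)}\,\kappa_\chi\,e_\chi.$$
By Lemma~\ref{koszul}(i), $\kappa_\chi$ vanishes on $Q^T_p$ unless $p_\chi=p$.
\end{proof}

One collection of flattenings will play a special role.

\begin{defn}\label{Qzeta}
For each irreducible component $Y$ of $X^\zeta$, let $I_Y\subset Z$ be its prime ideal. Let $\pi:Q_\zeta\to X^\zeta$ be the disjoint union of the flattenings of the modules $He/I_YHe$, and let $\cP$ be the resulting bundle on $Q_\zeta$.
\end{defn}

By (C1), the $G$-invariant part of $He/I_YHe$ is $Z/I_Y$. So this module has annihilator $I_Y$, and
\begin{equation}\label{trivial}
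\cP^G=\cO_{Q_\zeta}
\end{equation}
as equivariant bundles. The map $\pi:Q_\zeta\to X^\zeta$ is projective and surjective. The element $\zeta$ acts trivially on $Q_\zeta$, since it does so on a dense open subset.

\section{Hamiltonian flows and weights}\label{sec:weights}

Our goal in this section is to descend cohomology classes from $Q_\zeta$ to $X^\zeta$. Sheaves here have rational coefficients, and all functors between them are derived.

Each symplectic leaf $\cL$ of a fiber of $\cX\to\CC$ is $T$-stable. We call the connected components of the manifolds $\cL^\zeta$ the \textbf{strata} of $\cX^\zeta$. Each fiber contains finitely many strata, and those over $a\neq0$ are the sets $\Sigma\times\{a\}$ for strata $\Sigma$ of $X^\zeta$. We say that a constructible complex on a locally closed union of strata is \textbf{stratified} if its cohomology sheaves are locally constant on each stratum.

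\begin{lemma}\label{flows}
(i) Let $i$ be an inclusion between locally closed subvarieties of $\cX^\zeta$ that are unions of strata. Then $i_*$, $i_!$, $i^*$, $i^!$, and $i_{!*}$ preserve the property of being stratified.

(ii) On $X^\zeta$ or $(V/G)^\zeta$, every simple perverse constituent of a stratified complex has the form $\IC(\Sigma,\cE)$ for a stratum $\Sigma$ and an irreducible local system $\cE$ on it. Such constituents are stratified.

(iii) The complex $\pi_*\QQ_{Q_\zeta}$ is stratified.
\end{lemma}
\begin{proof}
Let $f_1,\ldots,f_d$ be $\zeta$-invariant elements of $\bZ$. The local flows of their Hamiltonian vector fields fix $u$, preserve leaves, and commute with $\zeta$. Composing these flows near a point $x$ of $\cX^\zeta$ gives a holomorphic map
$$\Phi:D\times U\longrightarrow\cX^\zeta,$$
where $D\subset\CC^d$ is a polydisc and $U$ is an analytic neighborhood of $x$. We have $\Phi(0,y)=y$, the map $(s,y)\mapsto(s,\Phi(s,y))$ is an open embedding, and $\Phi(D\times\{y\})$ lies in the stratum of $y$. Let $\pr:D\times U\to U$ be the projection.

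We claim that $\cF$ is stratified if and only if $\Phi^*\cF\cong\pr^*\cF$ for all such $\Phi$. If $\cF$ is stratified, then the cohomology sheaves of $\Phi^*\cF$ are locally constant on the fibers of $\pr$. So $\Phi^*\cF$ is the pullback of its restriction to $\{0\}\times U$, by~\cite[Proposition~2.7.8]{KS}. For the converse, note that Hamiltonian vector fields span the tangent space of the leaf through $x$. Averaging over the powers of $\zeta$ shows that those of $\zeta$-invariant functions span the tangent space of the stratum. We may thus arrange that $\Phi$ maps $D\times\{x\}$ isomorphically onto a neighborhood of $x$ in its stratum. The claim follows.

Both $\Phi$ and $\pr$ are locally projections with fiber a polydisc of dimension $d$, and a union of strata has the same preimage under both. Pullback along either map therefore commutes with the functors in (i), with a shift by $d$ in the case of $i_{!*}$. This proves (i).

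The closure of a stratum is stable under the flows, so it is a union of strata. By (i) and the gluing construction of~\cite[Section~2.1]{BBD}, the perverse t-structure on each fiber restricts to the stratified complexes, and the simple objects of its heart are the $\IC(\Sigma,\cE)$. This proves (ii).

For (iii), let $f\in Z$ be $\zeta$-invariant. The derivation $\{f,-\}$ preserves each $I_Y$, because its flow preserves each component $Y$. The operator $m\mapsto D_f(m)e$ on $He$ satisfies the Leibniz rule with respect to $\{f,-\}$, and so it descends to $He/I_YHe$. By functoriality over the dual numbers, it defines a vector field on the Grassmannian of quotients of this module, lifting $\{f,-\}$. A vector field preserves each irreducible component, and the flattening is one of these. Since $\pi$ is proper, $\Phi$ lifts (after shrinking $D$ and $U$) to a map $D\times\pi^{-1}(U)\to Q_\zeta$ forming a cartesian square with $\Phi$. Proper base change gives $\Phi^*\pi_*\QQ\cong\pr^*\pi_*\QQ$.
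\end{proof}

\begin{lemma}\label{parity}
If $\cB$ is a stratified perverse sheaf on $(V/G)^\zeta$, then $\coh^k((V/G)^\zeta,\cB)=0$ for all odd $k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{flows}(ii), we may assume that $\cB=\IC(\Sigma,\cE)$. Choose $v\in V$ lying over a point of $\Sigma$. Let $G_v$ be its stabilizer, and let $V_v$ be the set of vectors with stabilizer $G_v$. The group $N_G(G_v)/G_v$ acts freely on $V_v$, and the quotient is the leaf $\cL$ containing $\Sigma$. The preimage of $\cL^\zeta$ in $V_v$ is the disjoint union of the fixed sets $V_v^{g\zeta}$, for $g$ in $N_G(G_v)/G_v$. Choose $g$ with $g\zeta v=v$, and let $U\subset V$ be the subspace fixed by $G_v$ and $g\zeta$.

The complement of $V_v^{g\zeta}$ in $U$ is the union of the proper subspaces $U\cap V^h$ with $h\notin G_v$. These subspaces and $U$ itself are fixed spaces of subgroups of the finite symplectic group generated by $G$ and $\zeta$. They all have even dimension, so the complement has complex codimension at least $2$. Thus $V_v^{g\zeta}$ is connected and simply connected, and it is the universal cover of $\Sigma$. This cover is finite, as is the map $U\to(V/G)^\zeta$. It follows that $\cB$ is a direct summand of the pushforward of $\QQ_U[\dim U]$. The cohomology of that pushforward lies in the even degree $-\dim U$.
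\end{proof}

We use the following properties of Saito's mixed Hodge modules~\cite[Sections~4.5 and~4.6]{Sa}. A complex has weights $\leq w$ if and only if the $k$-th cohomology group of each stalk has weights $\leq k+w$. Such a complex is an iterated extension of objects $\cF[-i]$ with $\cF$ simple and pure of weight $\leq i+w$. Intermediate extension preserves purity. If $\cF$ is pure of weight $w$, then its $k$-th hypercohomology has weights $\geq k+w$.

We also use the contraction lemma~\cite{Sp}: If $\CC^\times$ contracts an affine variety to a point, then the hypercohomology of an equivariant complex maps isomorphically to its stalk at that point.

\begin{thm}\label{weights}
(i) Let $\cF$ be a stratified pure Hodge module of weight $w$ on $X^\zeta$. Then $\coh^k(X^\zeta,\cF)$ is pure of weight $k+w$, and it vanishes for odd $k$.

(ii) Let $\cK$ be a stratified complex of mixed Hodge modules on $X^\zeta$ with weights $\leq0$. Then $\coh^k(X^\zeta,\cK)$ has weights $\leq k$.
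\end{thm}
\begin{proof}
Let $j:X^\zeta\times\CC^\times\to\cX^\zeta$ and $i:(V/G)^\zeta\to\cX^\zeta$ be the inclusions, and set
$$\cM=j_{!*}(\cF\boxtimes\QQ[1]),\qquad\cB=i^!\cM[1].$$
Then $\cM$ is pure of weight $w+1$. As $i$ is the inclusion of the zero set of the function $u$, the complex $\cB$ is perverse~\cite[Corollaire~4.1.12]{BBD}. It is stratified by Lemma~\ref{flows}(i). We have an exact sequence of mixed Hodge structures
$$
\coh^k(\cX^\zeta,\cM)\longrightarrow\coh^{k+1}(X^\zeta,\cF)\oplus\coh^k(X^\zeta,\cF)(-1)\longrightarrow\coh^k((V/G)^\zeta,\cB),
$$
whose middle term is the cohomology of $j^*\cM$, computed by the K\"unneth formula.

By the contraction lemma, the first term is the $k$-th cohomology of the stalk of $\cM$ at the vertex. It therefore has weights $\leq k+w+1$. Suppose that $k$ is odd. The last term vanishes by Lemma~\ref{parity}, so the middle term has weights $\leq k+w+1$. But its two summands have weights $\geq k+w+1$ and $\geq k+w+2$, respectively. Hence the first summand is pure and the second is zero. This proves (i), and (ii) follows from (i) and Lemma~\ref{flows}(ii).
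\end{proof}

Equivariant cohomology inherits a mixed Hodge structure from the varieties $S\times_T(\CC^{N+1}\setminus0)$, $N\gg0$, which approximate the Borel construction of a $T$-variety $S$. We write $W_\bullet$ for the weight filtration, extended to complex coefficients. Recall the localization theorem: Restriction $\coh^\bullet_T(S)\to\coh_T^\bullet(S^T)$ becomes an isomorphism when $\hbar$ is inverted.

\begin{prop}\label{descent}
(i) The kernel of the restriction map $\coh_T^\bullet(X^\zeta)\to A_c[\hbar]$ is the $\CC[\hbar]$-torsion submodule. In degree $k$, it equals $W_{k-1}\coh_T^k(X^\zeta)$.

(ii) Let $z\in A_c$. Suppose that some $x\in\coh_T^{2j}(Q_\zeta)$ restricts to $\hbar^jz(p)$ on $(Q_\zeta)^T_p$ for every $p\in X^T$. Then $\hbar^jz$ is the restriction of a class in $\coh_T^{2j}(X^\zeta)$.
\end{prop}
\begin{proof}
Let $\cC$ be the cone of $\QQ_{X^\zeta}\to\pi_*\QQ_{Q_\zeta}$. Its stalks are the reduced cohomology groups of the fibers of $\pi$, which are nonempty projective varieties. So each of the three complexes $\cK=\QQ_{X^\zeta}$, $\pi_*\QQ_{Q_\zeta}$, $\cC$ has weights $\leq0$. Each is stratified by Lemma~\ref{flows}(iii). By Theorem~\ref{weights}(ii), $\coh^k(\cK)$ has weights $\leq k$.

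Define $\coh_T^\bullet(\cK)$ by forming the same three complexes on the approximations to the Borel construction. There are Gysin sequences of mixed Hodge structures
\begin{equation}\label{gysin}
\coh^{k-1}(\cK)\longrightarrow\coh_T^{k-2}(\cK)(-1)\xrightarrow{\ \hbar\ }\coh_T^k(\cK)\longrightarrow\coh^k(\cK).
\end{equation}
By induction on $k$, the group $\coh_T^k(\cK)$ has weights $\leq k$. Set
$$\Pi(\cK)=\bigoplus_k\coh_T^k(\cK)/W_{k-1}.$$
The exact functor $\gr^W_k$ kills the first term of~\eqref{gysin}. Hence $\hbar$ acts injectively on $\Pi(\cK)$.

(i) The kernel is the torsion submodule by the localization theorem. The torsion in degree $k$ lies in $W_{k-1}$, since $\hbar$ is injective on $\Pi(\QQ_{X^\zeta})$. Conversely, $W_{k-1}$ lies in the kernel, since $\coh_T^k({\rm pt})$ is pure of weight $k$.

(ii) By the localization theorem for $X^\zeta$ and for $Q_\zeta$, the class $\hbar^Nx$ lies in the image of $\pi^*$ for large $N$. So the image of $x$ in $\Pi(\cC)$ is killed by $\hbar^N$, and is therefore zero. The sequence
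$$\Pi(\QQ_{X^\zeta})\longrightarrow\Pi(\pi_*\QQ_{Q_\zeta})\longrightarrow\Pi(\cC)$$
is exact. Thus $x=\pi^*y+x'$ with $y\in\coh_T^{2j}(X^\zeta)$ and $x'\in W_{2j-1}$. For each $p\in X^T$, the projective variety $\pi^{-1}(p)$ contains a $T$-fixed point. The class $x'$ restricts to zero at that point for reasons of weight, so $y$ restricts to $\hbar^jz(p)$ at $p$.
\end{proof}

\section{The equivariant cohomology ring}\label{sec:main}

We now determine the image of $\coh_T^\bullet(X^\zeta)$ in $A_c[\hbar]$. We first construct enough classes, and then show that there are no others.

\begin{prop}\label{lower}
If $z\in(A_c)^\zeta_j$, then $\hbar^jz$ is the restriction of a class in $\coh_T^{2j}(X^\zeta)$.
\end{prop}
\begin{proof}
We work on $Q_\zeta$ and take $q=\zeta^{-1}e^\hbar$. For $\lambda=\sum_g\lambda_g\,g$ in $\Lambda^\zeta$, the coefficient of the identity element of $G$ in $\lambda\Theta$ is
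$$
\theta(\lambda)=\sum_{g\in G}\lambda_g\det(1-qg\mid\h^*)\,\ch_g(\cP).
$$
By Lemma~\ref{lattice}(ii), each $\lambda_g\det(1-qg\mid\h^*)$ is a power series. So this formula defines an element of $\widehat\coh_T(Q_\zeta)$. The same lemma shows that
$$\mu=\frac1{|G|}\sum_{g\in G}\frac{g}{\det(1-qg\mid\h^*)}$$
lies in $\Lambda^\zeta$. By~\eqref{trivial}, we have $\theta(\mu)=\ch(\cP^G)=1$.

By Lemma~\ref{lattice}(i), the element $\hbar^jz\mu$ also lies in $\Lambda^\zeta$. On $(Q_\zeta)^T_p$, whose equivariant cohomology has no $\hbar$-torsion, Proposition~\ref{block} gives
$$\theta(\hbar^jz\mu)=\hbar^jz(p)\,\theta(\mu)=\hbar^jz(p).$$
Now apply Proposition~\ref{descent}(ii) to the component of $\theta(\hbar^jz\mu)$ in degree $2j$.
\end{proof}

For the rest of this section, we take $q=\zeta e^\hbar$. We write $\coh^T_\bullet$ for equivariant Borel--Moore homology. The $\CC[\hbar]$-module $\coh^T_\bullet(\Aff)$ is free on $[\Aff]$, and the class $[0]$ of the origin is a nonzero multiple of $\hbar^{2n}[\Aff]$. For a proper equivariant map $f:S\to\Aff$ and a class $\gamma\in\coh_\bullet^T(S)$, define $\int\gamma\in\CC[\hbar^{\pm1}]$ by
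$$f_*\gamma=\Bigl(\int\gamma\Bigr)[0].$$
If $\gamma$ has degree $2k$, then $\int\gamma\in\CC\hbar^{-k}$. So the integral extends, with values in $\CC((\hbar))$, to infinite sums of classes whose degrees are bounded above. We allow such sums below. If $\gamma$ restricts to zero on $S\setminus f^{-1}(0)$, then $f_*\gamma$ comes from the homology of the origin, and hence $\int\gamma\in\CC[[\hbar]]$.

For any flattening $Q$ and any class $\gamma$ in $\coh^T_\bullet(Q^\zeta)$, set
$$J(\gamma)=\int\Theta\cap\gamma\ \in\ \CC((\hbar))\ot\ZG.$$

\begin{lemma}\label{integral}
(i) The element $J(\gamma)$ lies in $\Lambda^\zeta$.

(ii) If $x\in\coh_T^{2j}(X^\zeta)$ restricts to $\hbar^jz$ on $X^T$, then $J(\pi^*x\cap\gamma)=\hbar^jz\,J(\gamma)$.
\end{lemma}
\begin{proof}
We may assume that $\gamma$ is homogeneous.

(i) Let $S$ be the part of $\cQ^\zeta$ on which $u$ lies in the real interval $[0,1]$. It is proper over $\Aff$, and it contains $Q^\zeta$ as the closed subset $u=1$. The complement of $\cQ_0^\zeta$ in $S$ is $Q^\zeta\times(0,1]$, whose equivariant Borel--Moore homology is zero. So the image of $\gamma$ in $\coh_\bullet^T(S)$ is also the image of a class $\gamma_0$ on $\cQ_0^\zeta$. As $\cP$ is defined on all of $S$, the projection formula gives $\int\ch_g(\cP)\cap\gamma=\int\ch_g(\cP)\cap\gamma_0$.

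Let $a$ be the coefficient of $g^{-1}$ in $J(\gamma)$. Then
$$
\det(1-q^{-1}g\mid\h)\;a=\int\sum_i(-1)^i\ch_g(\Wedge^iV\ot\cP)\cap\gamma_0.
$$
By Lemma~\ref{koszul}(ii), the integrand restricts to zero away from the preimage of $0\in\Aff$. The right side is therefore a power series. By Lemma~\ref{lattice}(ii), the determinant vanishes to order $n-\cod_\zeta(g^{-1})$. This is the condition defining $\Lambda^\zeta$.

(ii) By the localization theorem in Borel--Moore homology, some $\hbar^N\gamma$ is a sum of classes pushed forward from the varieties $Q^T_p$. On $Q_p^T$, the class $\pi^*x$ equals $\hbar^jz(p)$, and $z(p)\Theta=z\Theta$ by Proposition~\ref{block}.
\end{proof}

\begin{lemma}\label{span}
As $Q$ runs over all flattenings and $\gamma$ over all classes on $Q^\zeta$, the elements $J(\gamma)$ span $\Lambda^\zeta$ over $\CC[[\hbar]]$.
\end{lemma}
\begin{proof}
A finitely generated graded $R$-module $N$ has a character $\langle N\rangle\in\CC(q)$, defined by the equation $[N]=\langle N\rangle[\CC]$ in the equivariant Grothendieck group of $\Aff$. We embed $\CC(q)$ in $\CC((\hbar))$ by $q=\zeta e^\hbar$. For a finitely generated graded $H$-module $M$, set
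$$
J(M)=\sum_{g\in G}\det(1-qg\mid\h^*)\sum_{\chi\in\Irr G}\chi(g)\,\langle\Hom_G(\chi,M)\rangle\;g^{-1}.
$$
This is additive on exact sequences. By (C1), $H\ot_{\CC G}\chi$ is isomorphic to $S(\h^*)\ot S(\h)\ot\chi$ as a graded module over $R$ and $G$. Hence
$$
J(H\ot_{\CC G}\chi)=\sum_{g\in G}\frac{\chi(g)}{\det(1-q^{-1}g\mid\h)}\;g^{-1}.
$$
These elements span $\Lambda^\zeta$, by Lemma~\ref{lattice}(ii). It thus suffices to show that every $J(M)$ lies in the span of the $J(\gamma)$. We use induction on the dimension of the support of $M$.

If $M\neq0$, the elements killed by a fixed associated prime in $Z$ form a nonzero graded $H$-submodule with prime annihilator. So $M$ has a finite filtration whose quotients have prime annihilators, and we may assume that $M$ itself has one. Let $Q$ be its flattening, and let $Q'\to Q$ be a projective equivariant resolution of singularities. Let $\nu$ be the normal bundle of $Q'^{\,\zeta}$ in $Q'$. Since $\zeta$ has no eigenvalue $1$ on $\nu$, we may define
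$$
\gamma'=\frac{\td^T(Q'^{\,\zeta})}{\sum_i(-1)^i\ch(\Wedge^i\nu^*)}\cap[Q'^{\,\zeta}].
$$
For every equivariant bundle $\cE$ on $Q'$, the Lefschetz--Riemann--Roch formula states that
$$\sum_i(-1)^i\langle\coh^i(Q',\cE)\rangle=\int\ch(\cE)\cap\gamma'.$$
(Localization in K-theory and in homology reduces the two sides to the same Riemann--Roch integral over the smooth projective variety $Q'^{\,T}$; see~\cite[Chapter~5]{CG}.) We apply this formula to the pullbacks of the bundles $\Hom_G(\chi,\cP)$. If $\gamma$ is the pushforward of $\gamma'$ to $Q^\zeta$, we find that
$$J(\gamma)=\sum_i(-1)^iJ(\coh^i(Q',\cP)).$$

The map from $Q'$ to the support of $M$ is an isomorphism over a dense open set on which $M$ is locally free. So the kernel and cokernel of $M\to\coh^0(Q',\cP)$, and the modules $\coh^i(Q',\cP)$ for $i>0$, are finitely generated graded $H$-modules with supports of smaller dimension. By induction, $J(M)-J(\gamma)$ lies in the required span.
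\end{proof}

\begin{thm}\label{main}
Let $G$ be any complex reflection group, $c$ any parameter, and $\zeta$ any root of unity. Restriction to the $T$-fixed points induces an isomorphism of graded $\CC[\hbar]$-algebras
$$
\coh_T^\bullet(X_c^\zeta)/{\rm torsion}\ \cong\ \Rees^\zeta(A_c).
$$
The torsion in degree $k$ is $W_{k-1}\coh^k_T(X_c^\zeta)$. In particular,
$$
\coh_T^\bullet(X_c)/{\rm torsion}\ \cong\ \bigoplus_{j\geq0}\hbar^j\,(A_c\cap F^1_j).
$$
\end{thm}
\begin{proof}
Proposition~\ref{descent}(i) identifies the kernel of restriction. The image contains $\Rees^\zeta(A_c)$ by Proposition~\ref{lower}, and it is zero in odd degrees.

Suppose that $x\in\coh_T^{2j}(X^\zeta)$ restricts to $\hbar^jz$. By Lemma~\ref{integral},
$$\hbar^jz\,J(\gamma)=J(\pi^*x\cap\gamma)\in\Lambda^\zeta$$
for every flattening and every $\gamma$. Lemma~\ref{span} then gives $\hbar^jz\Lambda^\zeta\subset\Lambda^\zeta$, so $z\in(A_c)_j^\zeta$ by Lemma~\ref{lattice}(i). The last statement follows from Lemma~\ref{zetaone}.
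\end{proof}

\section{Fixed loci and K-theory}\label{sec:fixed}

We now draw consequences for the fixed loci. Theorem~\ref{main} already has content in degree zero, where there is no torsion.

\begin{cor}\label{components}
Every connected component of $X_c^\zeta$ contains a $T$-fixed point. Assign to each component the set of $\chi$ for which $p_\chi$ lies in it. The resulting sets are exactly the minimal nonempty unions $B$ of families such that
$$
\sum_{\chi\in B}\chi(g)\overline{\chi(h)}=0\qquad\text{whenever}\quad\cod_\zeta(g)\neq\cod_\zeta(h).
$$
\end{cor}
\begin{proof}
Since $W_{-1}\coh_T^0=0$, the theorem identifies the algebra of locally constant functions on $X^\zeta$ with $(A_c)_0^\zeta$, by restriction to $X^T$. Let $B$ be a union of families, and let $C$ be the conjugacy class of $g$. The coefficient of $h$ in the product of $\sum_{\chi\in B}e_\chi$ with the class sum of $C$ is
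$$\frac{|C|}{|G|}\sum_{\chi\in B}\chi(g)\overline{\chi(h)}.$$
So this idempotent lies in $(A_c)_0^\zeta$ exactly when the sum vanishes for $\cod_\zeta(h)>\cod_\zeta(g)$. Complex conjugation exchanges the roles of $g$ and $h$.
\end{proof}

This orthogonality condition resembles the one defining the generalized blocks of K\"ulshammer, Olsson, and Robinson~\cite{KOR}.

\begin{example}
Let $G=\Sym_4$ act on $\CC^4$, let $c\neq0$, and let $\zeta=-1$. The families are singletons, and $4-\cod_\zeta(g)$ is the number of cycles of $g$ of even length. Thus $F_2^\zeta$ is spanned by the class sum of $g_0=(12)(34)$. No irreducible character vanishes at $g_0$, so $(A_c)_0^\zeta=\CC$. An element $\sum_\chi z_\chi e_\chi$ lies in $(A_c)_1^\zeta$ exactly when
$$\sum_\chi z_\chi\,\chi(g_0)\,\chi(h)=0\qquad\text{for }h=1\text{ and }h=(123).$$
These two conditions are independent, and $(A_c)^\zeta_2=\ZG$. The successive quotients of the filtration have dimensions $1,2,2$. This agrees with~\cite{BM}, where the fixed locus is identified with a smooth Calogero--Moser space of type $B_2$.
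\end{example}

The next statement was obtained in~\cite{BM} for components of fixed loci in smooth spaces. Its relation to the conjectures of Bonnaf\'e and Rouquier is discussed in~\cite[Section~6]{Bo}.

\begin{cor}
Let $X_{c'}$ be a Calogero--Moser space of another reflection group, and let $\varphi:X_{c'}\to X_c$ be a $T$-equivariant morphism. Then pullback of functions on the fixed points, $A_c\to A_{c'}$, respects the codimension filtrations.
\end{cor}
\begin{proof}
The map $\varphi^*$ commutes with restriction to fixed points. By Theorem~\ref{main}, it carries $\Rees(A_c)$ into $\Rees(A_{c'})$.
\end{proof}

The descriptions for the various $\zeta$ combine into a single statement. Let $K_T(X_c)$ be the even topological K-theory of $X_c$, equivariant for the unit circle in $T$, with complex coefficients. It is an algebra over $\CC[q^{\pm1}]$, where $q$ is now an indeterminate. Set
$$
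\Lambda=\Bigl\{\sum_ga_g\,g\in\CC(q)\ot\ZG\ :\ a_g\det(1-qg\mid\h)\in\CC[q^{\pm1}]\text{ for all }g\Bigr\}.
$$

\begin{cor}\label{Ktheory}
Restriction to the $T$-fixed points induces an isomorphism of $\CC[q^{\pm1}]$-algebras
$$K_T(X_c)/{\rm torsion}\ \cong\ \{a\in A_c[q^{\pm1}]:a\Lambda\subset\Lambda\}.$$
\end{cor}
\begin{proof}
The variety $X$ has the equivariant homotopy type of a finite $S^1$-CW complex~\cite{PS}. For such a space, the completion of equivariant K-theory at $q=\xi$ is naturally isomorphic to $\widehat\coh_T(X^\xi)$, with $q=\xi e^\hbar$, for every $\xi\in\CC^\times$~\cite[Theorem~3.9]{FHT}.

The kernel of restriction is the torsion submodule, by localization. The image of restriction and the right side of the formula are submodules of the finitely generated module $A_c[q^{\pm1}]$, so it suffices to compare their completions. If $\xi$ is not a root of unity, both completions are $A_c[[\hbar]]$. If $\xi=\zeta$ is a root of unity, then the completion of $\Lambda$ is $\Lambda^\zeta$. This lattice has a homogeneous basis, so a power series preserves it exactly when each of its terms does. By Lemma~\ref{lattice}(i) and Theorem~\ref{main}, both completions are $\prod_j\hbar^j(A_c)_j^\zeta$.
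\end{proof}

\section{Minimal models}\label{sec:minimal}

Although $V/G$ rarely has a symplectic resolution, it always has a \textbf{minimal model}: a projective crepant birational map $Y\to V/G$ with $Y$ terminal and $\QQ$-factorial. We now transfer Theorem~\ref{main} to $Y$.

We need the following results of Namikawa~\cite{Nam} and Bellamy~\cite[Theorem~1.4]{Be2}, which are collected in~\cite{BST}. The variety $Y$ is the fiber at $c=0$ of a family over the space of all parameters. This family has a projective map to the family of Calogero--Moser spaces, equivariant for $T$ and for the contracting action. The map is an isomorphism over the complement of finitely many hyperplanes, and we call the parameters in this complement \textbf{generic}. At each point of $Y$, the family is formally a product of $Y$ with the base. By Artin approximation, it is then a product locally in the analytic topology.

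\begin{thm}\label{minimal}
Let $G$ be any complex reflection group, let $Y$ be a minimal model of $(\h\oplus\h^*)/G$, and let $c$ be generic. Then, as graded $\CC[\hbar]$-algebras,
$$\coh_T^\bullet(Y)/{\rm torsion}\ \cong\ \Rees(A_c).$$
\end{thm}
\begin{proof}
Pull back the family along $u\mapsto u^2c$. We obtain a projective map $\cY\to\cX$ which is an isomorphism over $u\neq0$ and has fiber $Y\to V/G$ over $u=0$. By the contraction lemma, $\cY$ and $Y$ both have the cohomology of the fiber over the vertex. So restriction $\coh^\bullet(\cY)\to\coh^\bullet(Y)$ is an isomorphism.

The local product structure gives a long exact residue sequence
$$
\cdots\longrightarrow\coh^k(\cY)\longrightarrow\coh^k(X\times\CC^\times)\longrightarrow\coh^{k-1}(Y)\longrightarrow\cdots.
$$
Let $\omega$ be the class of $du/u$. For $a\in\coh^\bullet(\cY)$, the residue of $\omega\smile a$ is $a|_Y$. The residue map is therefore surjective, and
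$$\coh^\bullet(X\times\CC^\times)=\coh^\bullet(\cY)\oplus\omega\,\coh^\bullet(\cY).$$
Dividing by the ideal generated by $\omega$ shows that restriction $\coh^\bullet(\cY)\to\coh^\bullet(X)$ is an isomorphism.

The inclusions of $Y$ and $X$ in $\cY$ are $T$-equivariant, so they induce isomorphisms on equivariant cohomology as well. Now apply Theorem~\ref{main}.
\end{proof}

\section{Ordinary cohomology}\label{sec:ordinary}

We close by comparing $\coh^\bullet(X_c)$ with $\gr A_c$, which is a subalgebra of the volume algebra by Remark~\ref{volume}.

\begin{cor}\label{ordinary}
For all $G$ and $c$, there is an injective homomorphism of graded algebras
$$\gr A_c\ \hookrightarrow\ \bigoplus_k\coh^k(X_c)/W_{k-1}.$$
Moreover, the following are equivalent:

(i) $X_c$ has no cohomology in odd degrees,

(ii) $\coh_T^\bullet(X_c)$ is torsion free,

(iii) $\coh_T^\bullet(X_c)\cong\Rees(A_c)$ and $\coh^\bullet(X_c)\cong\gr A_c$.

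\noindent
These conditions hold whenever $X_c$ is rationally smooth.
\end{cor}
\begin{proof}
In the notation of the proof of Proposition~\ref{descent}, Theorem~\ref{main} says that $\Pi(\QQ_X)=\Rees(A_c)$. Applying $\gr_k^W$ to~\eqref{gysin} gives the injection.

If (i) holds, the spectral sequence of the Borel construction degenerates, which gives (ii). If (ii) holds, the Gysin sequence shows that $\coh^\bullet(X)=\coh_T^\bullet(X)/(\hbar)$, and (iii) follows from Theorem~\ref{main}. Clearly (iii) implies (i). If $X$ is rationally smooth, then $\QQ_X[2n]$ is a pure Hodge module, and (i) holds by Theorem~\ref{weights}(i).
\end{proof}

For smooth $X_c$ the families are singletons~\cite{Go}, and the corollary recovers the theorems of Etingof and Ginzburg and of Bonnaf\'e and Shan. In type $B_n$, for instance, the $2j$-th Betti number of a smooth $X_c$ counts the pairs of partitions $(\lambda,\mu)$ of total size $n$ in which $\lambda$ has $n-j$ parts. We use this count to check that the quotient by torsion in Theorem~\ref{main} is needed.

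\begin{example}
Consider the cyclic quiver with vertices $0$ and $1$, with a one-dimensional framing at $0$. Let $\mathfrak M(v_0,v_1)$ be the variety of semisimple representations of its deformed preprojective algebra with parameter $(0,1)$ and dimension vector $(v_0,v_1)$. We use the facts about these varieties recalled in~\cite[Section~2]{BM}.

Reflecting alternately at the vertices $1$ and $0$ carries $(17,19)$ to $(13,13)$, with parameter $(-4,5)$. It carries $(16,19)$ to $(7,7)$, with parameter $(-6,7)$. Thus $X=\mathfrak M(17,19)$ is a Calogero--Moser space of type $B_{13}$, and $S=\mathfrak M(16,19)$ is a smooth one of type $B_7$, all of whose points are simple representations. A simple representation not involving the framing has dimension vector orthogonal to the parameter, so it is the one-dimensional representation $L_0$ at the vertex $0$. The nonsimple points of $X$ are therefore the sums $M\oplus L_0$ with $M\in S$, and they form a closed copy of $S$.

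Let $\widetilde X\to X$ be Nakajima's resolution, which parametrizes representations generated by the framing. It is an isomorphism away from $S$. The preimage $E$ of $S$ is the projective bundle with fibers $\mathbb P\Ext^1(M,L_0)$ (see~\cite[Section~4]{Nak2}), and
$$\dim\Ext^1(M,L_0)=1+2\cdot19-2\cdot16=7.$$
The variety $\widetilde X$ is diffeomorphic to a smooth Calogero--Moser space of type $B_{13}$, by~\cite[Corollary~4.2]{Nak1}. The count above gives $\dim\coh^{10}(\widetilde X)=36$, while
$$
\dim\coh^{10}(E)-\dim\coh^{10}(S)=\sum_{j=0}^4\dim\coh^{2j}(S)=1+2+5+10+19=37.
$$
So the first map in the Mayer--Vietoris sequence
$$\coh^{10}(\widetilde X)\oplus\coh^{10}(S)\longrightarrow\coh^{10}(E)\longrightarrow\coh^{11}(X)$$
is not surjective. Hence $\coh^{11}(X)\neq0$, and $\coh_T^\bullet(X)$ has torsion by Corollary~\ref{ordinary}.
\end{example}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

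\bibitem{Be1} G.~Bellamy, \emph{On singular Calogero--Moser spaces}, Bull. Lond. Math. Soc. 41 (2009), 315--326.

\bibitem{Be2} G.~Bellamy, \emph{Counting resolutions of symplectic quotient singularities}, Compos. Math. 152 (2016), 99--114.

\bibitem{BST} G.~Bellamy, T.~Schedler, and U.~Thiel, \emph{Hyperplane arrangements associated to symplectic quotient singularities}, Banach Center Publ. 116 (2018), 25--45.

\bibitem{Bo} C.~Bonnaf\'e, \emph{Calogero--Moser spaces vs unipotent representations}, arXiv:2112.13684.

\bibitem{BM} C.~Bonnaf\'e and R.~Maksimau, \emph{Fixed points in smooth Calogero--Moser spaces}, Ann. Inst. Fourier 71 (2021); arXiv:1803.04287.

\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier, \emph{Cherednik algebras and Calogero--Moser cells}, arXiv:1708.09764.

\bibitem{BS} C.~Bonnaf\'e and P.~Shan, \emph{On the cohomology of Calogero--Moser spaces}, Int. Math. Res. Not. (2020); arXiv:1708.09729.

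\bibitem{BG} K.~A.~Brown and I.~Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003), 193--216.

\bibitem{CG} N.~Chriss and V.~Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem{EG} P.~Etingof and V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002), 243--348.

\bibitem{FHT} D.~Freed, M.~Hopkins, and C.~Teleman, \emph{Twisted equivariant K-theory with complex coefficients}, J. Topol. 1 (2008), 16--44.

\bibitem{GK} V.~Ginzburg and D.~Kaledin, \emph{Poisson deformations of symplectic quotient singularities}, Adv. Math. 186 (2004), 1--57.

\bibitem{Go} I.~Gordon, \emph{Baby Verma modules for rational Cherednik algebras}, Bull. London Math. Soc. 35 (2003), 321--336.

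\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem{KOR} B.~K\"ulshammer, J.~B.~Olsson, and G.~R.~Robinson, \emph{Generalized blocks for symmetric groups}, Invent. Math. 151 (2003), 513--552.

\bibitem{LS} M.~Lehn and C.~Sorger, \emph{Symmetric groups and the cup product on the cohomology of Hilbert schemes}, Duke Math. J. 110 (2001), 345--357.

\bibitem{Nak1} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994), 365--416.

\bibitem{Nak2} H.~Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. 91 (1998), 515--560.

\bibitem{Nam} Y.~Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008), 259--314.

\bibitem{PS} D.~H.~Park and D.~Y.~Suh, \emph{Linear embeddings of semialgebraic $G$-spaces}, Math. Z. 242 (2002), 725--742.

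\bibitem{Sa} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{SW} A.~V.~Shepler and S.~Witherspoon, \emph{Finite groups acting linearly: Hochschild cohomology and the cup product}, Adv. Math. 226 (2011), 2884--2910.

\bibitem{Sp} T.~A.~Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 31 (1984), 271--282.

\bibitem{Va} E.~Vasserot, \emph{Sur l'anneau de cohomologie du sch\'ema de Hilbert de $\mathbf C^2$}, C. R. Acad. Sci. Paris S\'er. I Math. 332 (2001), 7--12.

\end{thebibliography}

\end{document}
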